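\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Polarised Calabi--Yau varieties]{Boundedness of Polarised Calabi--Yau Varieties in Large Characteristic}
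\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Birkar's theorems on polarised Calabi--Yau varieties to large characteristic, in every dimension. If $N$ is a nef and big Weil divisor on a klt Calabi--Yau $n$-fold in characteristic $p>p_0(n)$, then $|mN|$ is birational for some $m$ depending only on $n$. If $N$ is ample of bounded volume and $p$ is large in terms of that bound, then the varieties form a bounded family and lift to characteristic zero. We do not assume resolution of singularities or the minimal model program in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{0.5em}

\section{Introduction}

A Calabi--Yau variety has no preferred polarisation, and the polarisations which occur in birational geometry are often Weil divisors of unknown Cartier index. In characteristic zero, Birkar \cite[Corollaries 1.4 and 1.6]{Bir} showed that a bounded multiple of such a divisor is nevertheless birational, and that a bound on its volume places the variety in a bounded family. His proof uses resolution of singularities, vanishing theorems, the MMP and the boundedness of Fano varieties. In positive characteristic the vanishing theorems fail, and resolution and the MMP are open in higher dimensions.

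Our main result is that these theorems hold once the characteristic is large.

\begin{theorem}\label{Main}
Fix positive integers $n$ and $I$. There are $m_0$ and $p_0$ with the following property. Suppose that
\begin{itemize}
\item $X$ is a projective variety of dimension $n$ over an algebraically closed field of characteristic $p>p_0$;
\item $(X,B)$ is klt, $K_X+B\equiv 0$ and $IB$ is integral; and
\item $N$ is a nef and big integral divisor on $X$.
\end{itemize}
Then $|mN|$ and $|K_X+mN|$ define birational maps for all $m\geq m_0$.
\end{theorem}

Here $N$ is a $\Q$-Cartier Weil divisor, and no bound is assumed on the Cartier index of $N$ or of $K_X+B$. For $B=0$ both constants depend only on the dimension.

\begin{theorem}\label{Main2}
Fix positive integers $n$, $I$ and $v$. There are $m_1$ and $p_1$ with the following property. Let $(X,B)$ and $N$ be as in Theorem \ref{Main}, over a field $k$ of characteristic $p>p_1$, with $N$ ample and $N^n\leq v$. Then
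\begin{itemize}
\item $m_1N$ is a very ample Cartier divisor; and
\item $X$ is Cohen--Macaulay and has a projective lift to $W(k)$.
\end{itemize}
In particular the couples $(X,\operatorname{Supp}B)$ are bounded over $\mathbb{Z}$.
\end{theorem}

The characteristic has to be large for two reasons. A certain fibration has fibres of bounded multiplicity, and we need them to be geometrically reduced. We also import resolutions and log canonical models of bounded families from characteristic zero. The constants are not effective, and small characteristics are not treated.

The method extends beyond the Calabi--Yau case if the log discrepancies are bounded below.

\begin{theorem}\label{Main3}
Fix a positive integer $n$ and $\epsilon,\delta>0$. There are $m_0$ and $p_0$ with the following property. Suppose that
\begin{itemize}
\item $X$ is a projective variety of dimension $n$ over an algebraically closed field of characteristic $p>p_0$;
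\item $(X,B)$ is $\epsilon$-lc and the non-zero coefficients of $B$ are at least $\delta$;
\item $N$ is a nef and big integral divisor on $X$; and
\item $N-(K_X+B)$ and $N+(K_X+B)$ are pseudo-effective.
\end{itemize}
Then $|mN|$ and $|K_X+mN|$ define birational maps for all $m\geq m_0$.
\end{theorem}

\begin{remark}
For $B=0$ this is the analogue of \cite[Theorem 1.1]{Bir}, with the extra hypothesis that $N+K_X$ is pseudo-effective. That hypothesis holds in all three cases singled out there, namely $N=K_X$, $N=-K_X$ and $K_X\equiv 0$. Birkar's Calabi--Yau statements are also somewhat more general than ours. They allow coefficients in a DCC set, a big divisor in Theorem \ref{Main}, and a nef and big divisor in Theorem \ref{Main2}.
\end{remark}

The earlier results of this kind in positive characteristic known to us concern dimension at most three. Alexeev \cite{Ale} treated surfaces. Zhang \cite{Zha} and Sato \cite{Sat} proved birationality criteria for adjoint systems and applied them to threefolds. Liu \cite{Liu} and Jiang \cite{Jia} recently bounded $\epsilon$-lc Fano threefolds in large characteristic. In any dimension, Musta\c{t}\u{a} and Schwede \cite{MS} showed that birationality follows from a lower bound on Seshadri constants at very general points, and the problem of finding such bounds is raised in \cite{MS} and \cite{Sat}. We prove Theorems \ref{Main} and \ref{Main3} by giving such a bound, in Theorem \ref{seshadri}.

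After fixing definitions and recording some lemmas, we show in Section \ref{S-fib} that a very small Seshadri constant produces a separable fibration with birationally bounded fibres. In characteristic zero this circle of ideas is due to Ein--K\"uchle--Lazarsfeld \cite{EKL}, Hwang--Keum \cite{HK} and Ambro--Ito \cite{AI}; we replace their differentiation by the trace of Frobenius. Section \ref{S-model} constructs a bounded log smooth model of the fibre, in the spirit of \cite{HMX} and \cite{Sat}. On this model a bounded multiple of $N$ is close to a numerically trivial integral divisor. Section \ref{S-desc} shows that such a divisor can be subtracted from a linear system on $X$ without losing the moving part on the fibre. This combines the iteration used for weak positivity \cite{Vie,Pat} with Diophantine approximation as in \cite{Sho}. Repeated subtraction gives a contradiction, and the theorems are deduced in Section \ref{S-res}.

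\section{Definitions}

\subsection{Polarised Pairs}

The ground field $k$ is algebraically closed of characteristic $p>0$. A \emph{pair} $(X,B)$ consists of a normal projective variety and an effective $\Q$-divisor with $K_X+B$ $\Q$-Cartier. For a prime divisor $S$ on a normal birational model, $v_S$ is its valuation and $a(S,X,B)$ is its log discrepancy. The pair is \emph{klt} if all log discrepancies are positive, and \emph{$\epsilon$-lc} if they are at least $\epsilon$. For a $\Q$-divisor $D$ we view $H^0(X,D)$ as the space of rational functions $g$ with $\dv g+D\geq 0$, together with $0$.

\begin{definition}
A \emph{polarised pair} $(X,B,N)$ is a pair together with a nef and big integral divisor $N$ such that $N\pm(K_X+B)$ are both pseudo-effective.
\end{definition}

For a polarised pair, $2N\pm(K_X+B)$ are big. Hence they are $\Q$-linearly equivalent to effective divisors, and so is $2N-K_X$.

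Fix an algebraically closed extension $\Omega$ of $k$ of infinite transcendence degree. A point $x\in X(\Omega)$ is \emph{generic} if it lies over the generic point of $X$. Such a point is smooth and lies on no divisor defined over $k$. The group $\Aut(\Omega/k)$ permutes the generic points transitively. Thus the Seshadri constant
\[\eta(N)=\inf_{x\in C\subseteq X_\Omega}\frac{N\cdot C}{\operatorname{mult}_xC}>0\]
does not depend on the generic point $x$.

\subsection{The Trace of Frobenius}

Throughout, $q=p^e$. On a normal variety $X$ of dimension $n$, let $\omega_X(D)$ be the sheaf of rational $n$-forms $\alpha$ with $\dv\alpha+D\geq 0$. The trace of $F^e$ is an additive map on rational $n$-forms satisfying $\Tr(g^q\alpha)=g\Tr(\alpha)$. In local coordinates at a smooth closed point it is given by
\[\Tr\Big(z^{a}\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}\Big)=z^{a/q}\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n},\]
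where $z^{a/q}$ is read as $0$ unless $q$ divides every entry of $a$. This formula gives the following facts.
\begin{itemize}
\item For an integral divisor $D$, the trace maps $F^e_*\omega_X(qD)$ to $\omega_X(D)$.
\item At a smooth closed point $x$ we have $\ord_x\Tr(\alpha)\geq \frac1q\ord_x\alpha-n$.
\item For an ideal $\fa\subseteq\OO_{X,x}$ and $u\in\OO_{X,x}$, we have $\Tr(u\,\omega_{X,x})\subseteq\fa\,\omega_{X,x}$ if and only if $u\in\fa^{[q]}$.
\end{itemize}

\subsection{Boundedness}\label{S-bdd}

A class of varieties, or of varieties with a reduced divisor, is \emph{bounded over $\mathbb{Z}$} if its members are geometric fibres of a projective family over a scheme of finite type over $\mathbb{Z}$. Geometrically integral subvarieties of bounded degree in a fixed projective space lie in finitely many Hilbert schemes over $\mathbb{Z}$, see \cite{Kle}.

We will argue by contradiction, with a sequence of examples indexed by $i$ whose characteristics tend to infinity. The index is usually suppressed. Fix a non-principal ultrafilter on the indices. Limits and the phrase \emph{almost all $i$} refer to this ultrafilter, and every assertion about a sequence is made for almost all $i$. A \emph{constant} is a number independent of $i$, and a quantity is \emph{bounded} if it is at most a constant. A bounded non-negative integer may be assumed constant.

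If $k_i$ are fields whose characteristics tend to infinity, their ultraproduct $\mathbf{k}$ has characteristic zero. A sequence of $k_i$-points of a scheme of finite type over $\mathbb{Z}$ gives a $\mathbf{k}$-point. Conversely, finitely many varieties, morphisms and divisors over $\mathbf{k}$ are defined over a finitely generated subring $R\subset\mathbf{k}$. The inclusion comes from maps $R\to k_i$, and each non-zero element of $R$ has non-zero image for almost all $i$. Hence these objects \emph{specialise} to almost all $k_i$, and keep any given constructible property.

\section{Preliminary Results}

We use three standard theorems. The first two hold over any algebraically closed field.

\begin{theorem}[Fujita approximation, \cite{Tak}]\label{approx}
Let $D$ be a big $\Q$-Cartier divisor on a projective variety of dimension $n$, and let $\gamma>0$. On some birational model the pullback of $D$ is $\Q$-linearly equivalent to $A+E$, with $A$ ample, $E\geq0$ and $A^n>\Vol(D)-\gamma$.
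\end{theorem}

\begin{theorem}[Fujita vanishing, \cite{Fuj}]\label{vanish}
Let $\mathcal F$ be a coherent sheaf and $A$ an ample Cartier divisor on a projective variety. There is $j_0$ such that $\mathcal F(jA+D)$ has no higher cohomology for any $j\geq j_0$ and any nef Cartier divisor $D$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{BCHM}}]\label{BCHM}
In characteristic zero, a projective klt pair with big log canonical divisor has a log canonical model.
\end{theorem}

The next lemma is a version of the criterion of \cite{MS} for Weil divisors.

\begin{lemma}\label{jets}
Let $(X,B,N)$ be a polarised pair of dimension $n$. Let $D$ be an integral divisor with $D\sim_\Q sN+E$, where $E\geq0$ and $s\eta(N)>6n$.
\begin{enumerate}
\item For any integral divisor $R$ on $X$ and $q\gg0$, the sheaf $F^e_*\omega_{X_\Omega}(qD+R)$ is generated by global sections at a generic point $x$.
\item $|K_X+D|$ is birational.
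\end{enumerate}
In particular $|mN|$ and $|K_X+mN|$ are birational when $(m-2)\eta(N)>6n$.
\end{lemma}

\begin{proof}
Since $N$ is nef and big, we can write $D\sim_\Q A+E'$ over $k$, where $E'\geq0$ and $A$ is ample with $\eta(A)>6n$. Let $x\neq x'$ be generic points. Then $A-6nE_x$ is ample on the blow-up of $x$, and similarly for $x'$. So $A-3n(E_x+E_{x'})$ is ample on the blow-up of both points.

Fix a sufficiently divisible $j_0$ and write $q=j+\rho$ with $j_0\mid j$ and $0\leq\rho<j_0$. By Serre vanishing, for $q\gg0$ the sections of $\omega_{X_\Omega}(\rho D+R+jA)$ take arbitrary values modulo $\mm_x^{3nj}$ and $\mm_{x'}^{3nj}$ simultaneously. The same then holds for $\omega_{X_\Omega}(qD+R)$, as $E'$ avoids both points. For large $q$ we have $\mm_x^{3nj}\subseteq\mm_x^{(n+1)q}\subseteq(\mm_x^2)^{[q]}$. Nakayama's lemma gives (1). Taking traces, we find that $\omega_{X_\Omega}(D)$ separates $x$ from $x'$ and separates tangent vectors at $x$. This gives (2).

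For the last assertion take $D=mN-K_X$ and $D=mN$.
\end{proof}

\begin{lemma}\label{pole}
Let $G\geq0$ be an integral divisor on a normal projective variety $X$ of dimension $n$. Let $f_1,\dots,f_n\in H^0(X,G)$ define a dominant map $\phi\colon X\dashrightarrow\PP^n$. Let $S$ be an exceptional prime divisor over $X$ whose centre on $\PP^n$ is a divisor other than the hyperplane at infinity. Then there is $\alpha\in H^0(X,\omega_X((n+1)G))$ with $\ord_S\alpha=-1$.
\end{lemma}

\begin{proof}
Let $V$ be the normalised graph of $\phi$. The morphism $\phi\colon V\to\PP^n$ is finite over points of codimension one, so $S$ is a divisor on $V$. Put $\mathcal M=\phi_*\omega_V(S)$. The trace $F^e_*\omega_V(S)\to\omega_V(S)$ is surjective in codimension one. Hence $F^e_*\mathcal M\to\mathcal M$ is surjective at the generic point of $\phi(S)$.

For $q\gg0$ the sheaf $(F^e_*\mathcal M)(n+1)$ is $0$-regular by Serre vanishing, so it is globally generated. Therefore some section $\alpha$ of $\mathcal M(n+1)$ has a pole along $S$. As $S$ is exceptional, the poles of $\alpha$ on $X$ are bounded by $(n+1)G$.
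\end{proof}

\begin{lemma}\label{degree}
Let $A$ be a very ample divisor on a smooth projective variety $T$ of dimension $d\geq1$ over an algebraically closed field. Write $\deg D=D\cdot A^{d-1}$.
\begin{enumerate}
\item If $D\geq0$ is integral, then $(\deg D)A-D$ is base point free.
\item Let $M$ be an integral divisor with $M\equiv D_1-D_2$, where $D_1,D_2\geq0$ are $\Q$-divisors and $\deg D_1+\deg D_2<1/A^d$. Then $M\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $z\in T$, a general linear projection $\pi\colon T\to\PP^d$ is finite and \'etale at $z$, and no other point of its fibre through $z$ lies on $D$. Then $\pi^*\pi_*D-D$ is a member of $|(\deg D)A-D|$ avoiding $z$. This proves (1).

In (2), the integer $\deg M$ has absolute value less than $1$, so it vanishes. This suffices if $d=1$. Let $d\geq2$ and let $D,D'\geq0$. By (1), the class $(\deg D)A-D$ meets both $D'\cdot A^{d-2}$ and $((\deg D')A-D')\cdot A^{d-2}$ non-negatively. It follows that $|D\cdot D'\cdot A^{d-2}|\leq A^d\deg D\deg D'$. Hence $|M^2\cdot A^{d-2}|<1$, so this integer vanishes too. Now $M\equiv0$ by the Hodge index theorem \cite{Kle}.
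\end{proof}

\begin{lemma}\label{resolution}
Take a sequence of fields whose characteristics tend to infinity. Over each, let $Z'\subseteq\PP^{n+1}$ be a geometrically integral variety of dimension $d$ and bounded degree. Let $V$ be a hypersurface of bounded degree which contains the hyperplane at infinity but not $Z'$. Then there are a birational morphism $T\to Z'$ from a smooth projective variety, divisors $\Sigma$ and $A$ on $T$, and a constant integer $c$ such that
\begin{itemize}
\item $\Sigma$ is geometrically snc and $T\setminus\Sigma$ is an open subset of $Z'\setminus V$;
\item $A$ is very ample, and $A^d$ and $\Sigma\cdot A^{d-1}$ are bounded; and
\item $H^0(T,A)$ consists of polynomials of degree at most $c$ in the affine coordinates.
\end{itemize}
All these data are specialisations of data over the ultraproduct.
\end{lemma}

\begin{proof}
The sequence defines a geometrically integral variety and a hypersurface over the ultraproduct. Take a log resolution there, and a very ample divisor $A'$ on it. Write a basis of $H^0(A')$ as $P_0/P,\dots,P_s/P$ with polynomials $P_j$ and $P$, and set $A=A'-\dv P$. Now specialise as in Section \ref{S-bdd}.
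\end{proof}

\section{Small Seshadri Constants}\label{S-fib}

Consider a sequence of polarised pairs $(X,B,N)$ of dimension $n$ with $p\to\infty$. For each one fix a generic point $x$, and an integer $m$ with $(m-2)\eta(N)>6n$.

Let $k\subseteq\KK\subseteq k(X)$ be a subfield with $k(X)/\KK$ regular of transcendence degree $d$, and put $r=n-d$. The closure $Z_0\subseteq X_\KK$ of the generic fibre of the corresponding rational map is geometrically integral. The point $x$ embeds $\KK$ in $\Omega$, and base change gives the \emph{fibre} $Z\subseteq X_\Omega$ through $x$. Its generic point is denoted $\zeta$.

\begin{definition}\label{adapted}
The subfields $\KK$ are \emph{adapted to $m$} if $d\geq1$ is constant and the following hold.
\begin{enumerate}
\item $(mN)^d\cdot Z$ is bounded.
\item If $r>0$, then for every constant $b$ and almost all $i$ there are $j\geq1$ and sections of $jN$ on $X_\Omega$ which generate an $\mm_\zeta$-primary ideal of $\OO_{X_\Omega,\zeta}$ of order at least $bj/m$.
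\end{enumerate}
\end{definition}

The aim of this section is to find such subfields when $m$ is as small as possible.

\begin{theorem}\label{fibration}
If $m\eta(N)$ is bounded, then there are subfields adapted to $m$.
\end{theorem}

For a positive integer $b$, let $U_{b,j}(x)\subseteq H^0(X_\Omega,jN)$ be the space of sections with $\ord_x\geq bj/m$. Here $j$ runs over the positive integers with $jN$ Cartier. Let $\Bs_b(x)$ be the common zero locus of all these sections. These loci increase with $b$. If $b>m\eta(N)$, there is a curve $C$ through $x$ with $N\cdot C<(b/m)\operatorname{mult}_xC$, and it lies in $\Bs_b(x)$.

Let $d$ be the maximum, over constants $b$, of the limit of $\dim_x\Bs_b(x)$. Then $d\geq1$, and there is a constant $b_0$ such that
\[\dim_x\Bs_b(x)=d\quad\text{for each constant }b\geq b_0\text{ and almost all }i.\]
If $d=n$, the spaces $U_{b_0,j}(x)$ are zero. Counting conditions gives $(mN)^n\leq b_0^n$, and $\KK=k$ is adapted to $m$.

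So assume $r=n-d>0$. Let $Z$ be a $d$-dimensional component of $\Bs_{b_0}(x)$ through $x$, with generic point $\zeta$. It is a component of $\Bs_b(x)$ for each constant $b\geq b_0$. We will show that it is a fibre.

Put $b_1=4b_0+n$. Let $\fa\subseteq\OO_{X_\Omega,x}$ be the ideal generated by the forms in $H^0(\omega_{X_\Omega}(2mN))$ with $\ord_x\geq4b_0$. This space of forms is defined over $k(x)$. Let $\fb_j$ be the base ideal of $U_{b_1,j}(x)$.

\begin{lemma}\label{sandwich}
The ideal $\fa$ vanishes on $Z$. For fixed $j$, $q\gg0$ and $a=\lfloor qm/j\rfloor$, we have $\fb_j^a\subseteq\fa^{[q]}$ at $x$. Consequently every $u\in U_{b,j}(x)$ with $b\geq b_1$ satisfies
\begin{equation}\label{order}
\ord_\zeta u\geq\frac{bj}{b_1m}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $0\leq D\sim_\Q2N-K_X$ over $k$. Let $\alpha$ be one of the forms generating $\fa$. For divisible $j$, the product of $\alpha^j$ and the section defining $jD$ is a section of $j(2m+2)N$. Its order at $x$ is at least $4b_0j\geq b_0j(2m+2)/m$, so it vanishes on $Z$. As $x\notin D$, the form $\alpha$ vanishes on $Z$.

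Let $u_1,\dots,u_a\in U_{b_1,j}(x)$. Put $\rho=qm-aj$, so $0\leq\rho<j$, and let $w$ be a section of $\omega_{X_\Omega}(qmN+\rho N)$. Then $\Tr(u_1\cdots u_aw)$ is a section of $\omega_{X_\Omega}(2mN)$. Its order at $x$ is at least $ajb_1/(qm)-n$, which exceeds $4b_0-1$ for large $q$. So it is one of the forms generating $\fa$. By Lemma \ref{jets} the sections $w$ generate $F^e_*\omega_{X_\Omega}$ at $x$. Hence $u_1\cdots u_a\in\fa^{[q]}$.

In particular $a\ord_\zeta u\geq q$ for $u\in U_{b_1,j}(x)$. Letting $q\to\infty$ proves \eqref{order} for $b=b_1$. For $b>b_1$, take $s$ divisible and multiply $u^{sb_1}$ by a section of $s(b-b_1)jN$ which does not vanish at $x$. The product lies in $U_{b_1,sbj}(x)$, and the first case applies.
\end{proof}

\begin{lemma}\label{bezout}
Let $\ell$ be the length of $\OO_{X_\Omega,\zeta}/\fa$. Then $\ell\leq b_1^n$ and $(mN)^d\cdot Z\leq b_1^n$.
\end{lemma}

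\begin{proof}
Take $j$ sufficiently divisible, so that $\fb_j$ is $\mm_\zeta$-primary at $\zeta$. Let $u_1,\dots,u_r$ be general in $U_{b_1,j}(x)$, and let $\mu$ be their intersection multiplicity at $\zeta$. There the colength of $(u_1,\dots,u_r)^a$ is $\mu\binom{a+r-1}{r}$, and that of $\fa^{[q]}$ is $q^r\ell$. Letting $q\to\infty$ in Lemma \ref{sandwich} gives
\[\ell\leq\mu\,(m/j)^r.\]

Let $P$ be the free part of $U_{b_1,j}(x)$ on the normalised blow-up of $\fb_j$. Let $V_s$ be the pushforward to $X_\Omega$ of the intersection of the members of $|P|$ given by $u_1,\dots,u_s$. Cutting $V_{s-1}$ by $u_s$ gives $V_s+Y_s$, where $Y_s$ is an effective cycle in the base locus. For $s<r$ no component of $Y_s$ contains $Z$, since $Z$ is a component of the base locus. So $Z$ has coefficient $\mu$ in $Y_r$. Since $N$ and $P$ are nef and $jN-P$ is effective,
\[j^rN^n\geq N^d\cdot(V_r+Y_r)\geq j^{-d}P^n+\mu\,N^d\cdot Z.\]
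Combining the two inequalities, we obtain
\[\ell\,(mN)^d\cdot Z\leq m^n\big(N^n-P^n/j^n\big).\]

On the blow-up of $x$, counting conditions shows that $N-(b_1/m)E_x$ has volume at least $N^n-(b_1/m)^n$. If this number is positive, Theorem \ref{approx} shows that $P^n/j^n$ approaches that volume as $j$ becomes more divisible. Otherwise we use $P^n\geq0$. In both cases $\ell\,(mN)^d\cdot Z\leq b_1^n$.

Both factors are at least $1$. Indeed $\fa$ vanishes on $Z$, and $|mN|$ defines an embedding near $x$ by Lemma \ref{jets}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibration}]
Choose $x'\in Z(\Omega)$ generic over the algebraic closure of $k(x)$. Since $x\in Z$, the point $x'$ is a generic point of $X$. So $x'=\sigma(x)$ for some $\sigma\in\Aut(\Omega/k)$.

By \eqref{order} we have $U_{b_1^2,j}(x)\subseteq U_{b_1,j}(x')$, and hence $\Bs_{b_1}(x')\subseteq\Bs_{b_1^2}(x)$. Near $x'$ the second locus is $Z$, while the first has dimension $d$. Thus $\Bs_{b_1}(x')=Z$ near $x'$. Applying $\sigma^{-1}$, we see that $\Bs_{b_1}(x)=\sigma^{-1}(Z)$ near $x$. Therefore $\sigma(Z)=Z$, and $Z$ is the only component of $\Bs_{b_1}(x)$ through $x$.

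It follows that $Z$ is stable under $\Aut(\Omega/k(x))$. So it is the support of $Z^\flat_\Omega$ for an integral subscheme $Z^\flat\subseteq X_{k(x)}$. The multiplicity of $Z^\flat_\Omega$ along $Z$ is a power of $p$. It is at most $\ell$, because $\fa$ is defined over $k(x)$ and vanishes on $Z^\flat$. Since $\ell$ is bounded and $p\to\infty$, this multiplicity is $1$. Hence $Z$ is defined over $k(x)$.

Let $\KK\subseteq k(x)$ be the residue field of the point of $\operatorname{Hilb}(X/k)$ given by $Z$. Then $Z$ comes from a geometrically integral variety $Z_0\subseteq X_\KK$. As $\sigma(Z)=Z$, the automorphism $\sigma$ fixes $\KK$ pointwise. The point $x'$ lies over the generic point of $Z_0$, so $x=\sigma^{-1}(x')$ does too. Thus the function field of $Z_0$ is $k(x)\cong k(X)$. This shows that $k(X)/\KK$ is regular and that $Z$ is the fibre through $x$.

Condition (1) of Definition \ref{adapted} is Lemma \ref{bezout}. Condition (2) follows from \eqref{order}, applied to $U_{bb_1,j}(x)$ with $j$ divisible.
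\end{proof}

\section{Bounded Models of the Fibre}\label{S-model}

In this section and the next we fix a sequence of polarised pairs and integers $m$ as at the start of Section \ref{S-fib}, together with subfields $\KK$ adapted to $m$. We assume that the non-zero coefficients of $B$ are at least a constant $\delta\in(0,1]$.

By Lemma \ref{jets} the system $|mN|$ is birational. Choose $G\in|mN|$ and functions $f_1,\dots,f_{n+1}\in H^0(X,G)$ which generate $k(X)$, with $f_1,\dots,f_n$ a separating transcendence basis. Put
\[\vartheta=df_1\wedge\dots\wedge df_n,\qquad K_X=\dv\vartheta.\]

\begin{proposition}\label{model}
There are a smooth projective model $T$ of $k(X)/\KK$, a geometrically snc divisor $\Sigma$, a very ample divisor $A$, and constants $c,c_1$ with the following properties. Degrees on $T$ are taken with respect to $A$.
\begin{enumerate}
\item $A^d$ and $\deg\Sigma$ are bounded.
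\item Every prime divisor of $T$ outside $\Sigma$ is a divisor on $X$, and is not a component of $B+G$.
\item $H^0(T,A)$ consists of polynomials in $f_1,\dots,f_{n+1}$ over $\KK$ of degree at most $c$.
\item The divisor $N_T=\sum_{S\subset T}v_S(N)S$ has degree at most $c_1/m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $f_j$ map $Z_0$ birationally onto a variety $Z'\subseteq\PP^{n+1}_\KK$. Let $H$ be the hyperplane at infinity. On a common model of $Z_0$ and $Z'$, the divisors $G$ and $H$ are nef and $G-H$ is effective. So $\deg Z'=H^d$ and $G\cdot H^{d-1}$ are at most $(mN)^d\cdot Z$, which is bounded.

Let $y_1,\dots,y_r$ be a separating transcendence basis of $\KK/k$. After reordering $f_1,\dots,f_n$, we may assume that $f_1,\dots,f_d$ is one for $k(X)/\KK$. For $j>d$, let $P_j(f_1,\dots,f_d,f_j)=0$ be the irreducible relation over $\KK$. Its degree is at most $\deg Z'$. Consider the polynomial of bounded degree
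\[J=\det\Big(\frac{\partial P_j}{\partial y_s}\Big)_{d<j\leq n,\ 1\leq s\leq r}\cdot\prod_{j=d+1}^{n+1}\frac{\partial P_j}{\partial f_j},\]
where $\partial/\partial y_s$ acts on coefficients. It does not vanish on $Z'$, because the relations are separable and $\vartheta\neq0$.

Let $S$ be a prime divisor of $Z'$ not contained in $H\cup\{J=0\}$. The relations $dP_j=0$ show that $df_1,\dots,df_n$ generate the differentials of $\OO_{Z',S}$ over $k$. Hence this local ring is regular and $\ord_S\vartheta=0$. Moreover $(f_1,\dots,f_n)$ maps $S$ onto a divisor of $\mathbb{A}^n_k$.

We have $K_X+(n+1)G\geq0$, so the $\Q$-Cartier divisor $\Gamma=K_X+B+(n+2)G$ satisfies $\Gamma\geq B+G$. If $S$ is a component of $B+G$, then $v_S(\Gamma)\geq\delta$. If $S$ is exceptional over $X$, take $\alpha$ as in Lemma \ref{pole}. Then $\Gamma-\dv(\vartheta/\alpha)$ is effective and $\Q$-Cartier, so $v_S(\Gamma)\geq v_S(\vartheta/\alpha)=1$. On the other hand $(n+3)G-\Gamma$ is big, and therefore
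\[\sum_S v_S(\Gamma)\,S\cdot H^{d-1}\leq\Gamma\cdot H^{d-1}\leq(n+3)\,G\cdot H^{d-1}.\]
Thus the divisors $S$ of these two kinds have bounded total degree. By a general projection to $\PP^d$, they lie in a hypersurface of bounded degree not containing $Z'$.

Let $V$ be the union of this hypersurface with $H$ and $\{J=0\}$. Lemma \ref{resolution} now gives (1), (2) and (3). By (3) we have $A\leq cH$. Hence $m\deg N_T=G\cdot A^{d-1}\leq c^{d-1}G\cdot H^{d-1}$, which gives (4).
\end{proof}

Spread $T$ out to a smooth projective morphism $W\to Y$ of smooth $k$-varieties with $k(Y)=\KK$. From now on $T$ denotes the fibre of $W_\Omega\to Y_\Omega$ through $x$, which is the base change of the model above. The birational map $W_\Omega\dashrightarrow X_\Omega$ is an isomorphism near $x$, and identifies the generic point of $T$ with $\zeta$. Subtracting elements of $\Omega$, we take $y_1,\dots,y_r$ to vanish on $T$. They then generate $\mm_\zeta$.

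Let $D$ be a $\Q$-Cartier divisor on $X_\Omega$ whose support does not contain $Z$. Pull it back to the graph of this birational map, push it forward to a divisor $D_W$ on $W_\Omega$, and let $D_T$ be the restriction of $D_W$ to $T$. This operation is linear and preserves effectivity. For divisors defined over $k$ it agrees with the formula in Proposition \ref{model}(4). Restriction of functions gives a map
\[H^0(X_\Omega,D)\to H^0(T,D_T),\]
whose image we write as $H^0(D)|_T$. By Proposition \ref{model}(3),
\begin{equation}\label{start}
H^0(T,A)\subseteq H^0(cG)|_T.
\end{equation}

Write $\vartheta=\vartheta_T\wedge dy_1\wedge\dots\wedge dy_r$, where $\vartheta_T$ is a relative $d$-form, and let $K_T$ be the divisor of $\vartheta_T$ on $T$. Define $\Lambda$ by
\[K_T+\Lambda=(K_X+B)_T.\]
Its coefficients are the numbers $1-a(S,X,B)$. By Proposition \ref{model}(2), $\Lambda$ is supported on $\Sigma$ and $N_T$ is integral outside $\Sigma$. Since $2N-(K_X+B)$ is big, $\deg(K_T+\Lambda)\leq2c_1/m$. If $K_X+B\equiv0$, then $K_T+\Lambda\equiv0$ by the negativity lemma.

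\begin{lemma}\label{dirichlet}
Let $D$ be a $\Q$-divisor on $T$ which is integral outside $\Sigma$. Suppose that $D$ is numerically equivalent to an effective $\Q$-divisor and that $\deg D\to0$. Let $\gamma>0$ be a constant. Then there are a constant integer $\tau\geq1$ and an integral divisor $M_0\equiv0$ such that
\[-\gamma\Sigma\leq\tau D-M_0\leq\gamma\Sigma.\]
\end{lemma}

\begin{proof}
We may assume $\gamma\deg\Sigma<1/(2A^d)$. The number of components of $\Sigma$ is bounded. So Dirichlet's theorem gives a bounded $\tau$ and an integral $M_0$ satisfying the inequalities. Since $\tau\deg D\to0$, Lemma \ref{degree}(2) shows that $M_0\equiv0$.
\end{proof}

\section{Subtracting Divisors}\label{S-desc}

\subsection{Lifting sections}

We first use condition (2) of Definition \ref{adapted} to relate the traces on $X_\Omega$ and on $T$. A similar use of the socle appears in \cite{CTX}.

\begin{lemma}\label{socle}
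Let $\lambda>0$ be a constant. For almost all $i$ the following holds. Let $Q\equiv tN$ be a $\Q$-Cartier divisor on $X_\Omega$ whose support does not contain $Z$, with $t\geq\lambda m$. Let $R\geq0$ be a divisor on $X$. Then for $q\gg0$ there are $u\in H^0(X_\Omega,qQ-R)$ and $0\neq u_0\in H^0(T,qQ_T)$ such that
\begin{equation}\label{restrict}
\frac{\Tr(gu\vartheta)}{\vartheta}\Big|_T=\frac{\Tr(g|_T\,u_0\vartheta_T)}{\vartheta_T}\qquad\text{for all }g\in\OO_{X_\Omega,\zeta}.
\end{equation}
\end{lemma}

\begin{proof}
If $r=0$, take any non-zero $u$, which exists as $Q$ is big. Suppose $r>0$. Apply Definition \ref{adapted}(2) with $b\geq2r/\lambda$. We get sections of $jN$ generating an ideal $\fb\subseteq\OO_{X_\Omega,\zeta}$ of order at least $bj/m$, which contains some power $\mm_\zeta^\nu$. Replacing $\fb$ by a power, we may assume that $jN$ also has a section which is a unit at $\zeta$.

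Let $a\geq0$ be maximal with $\fb^a\not\subseteq\mm_\zeta^{[q]}$. Since $\mm_\zeta^{rq}\subseteq\mm_\zeta^{[q]}$, we have $abj/m<rq$. So $a\leq a':=\lfloor qt/2j\rfloor$. Hence there is $u'\in H^0(X_\Omega,a'jN)$ with $u'\notin\mm_\zeta^{[q]}$ and $\fb u'\subseteq\mm_\zeta^{[q]}$. For some monomial $y^\alpha$ of degree less than $\nu$, the product $y^\alpha u'$ generates the socle of $\OO_{X_\Omega,\zeta}/\mm_\zeta^{[q]}$. The poles of $y^\alpha$ are bounded by a divisor $R'$ on $X$ independent of $q$.

The divisor $Q-\frac t2N$ is $\Q$-linearly equivalent to the sum of an ample divisor and an effective divisor avoiding $x$. Also $qQ-a'jN$ differs from $q(Q-\frac t2N)$ by $\rho N$ with $0\leq\rho<j$. So for $q\gg0$ there is a section $u''$ of $qQ-a'jN-R-R'$ which is a unit at $\zeta$. Put $u=y^\alpha u'u''$. Then $u\in H^0(X_\Omega,qQ-R)$, and at $\zeta$ we have
\[u\equiv(y_1\cdots y_r)^{q-1}u_0\pmod{y_1^q,\dots,y_r^q}\]
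for a non-zero rational function $u_0$ on $T$.

View $u$ as a section of the line bundle $\OO(\lfloor qQ_W\rfloor)$, and restrict it to the thickening of $T$ defined by $y_1^q,\dots,y_r^q$. This scheme has no embedded points. So the restriction is killed by every $y_s$ everywhere, not just at $\zeta$. The subsheaf of the structure sheaf killed by every $y_s$ is $(y_1\cdots y_r)^{q-1}\OO_T$. Thus $u_0\in H^0(T,qQ_T)$.

Finally, complete $y_1,\dots,y_r$ to local coordinates at a general closed point of $T$. The local formula for the trace then gives \eqref{restrict}.
\end{proof}

\begin{definition}
Let $L$ be an integral $\Q$-Cartier divisor on $X$ and $M$ an integral divisor on $T$. We call $(L,M)$ \emph{admissible} if $H^0(L)|_T$ contains a subspace of $H^0(T,M)$ which is base point free and defines a closed embedding of $T$.
\end{definition}

If $(L,M)$ is admissible, then $L_T-M\geq0$, and $H^0(T,jM)\subseteq H^0(jL)|_T$ for $j\gg0$. The next proposition is the main step of the proof.

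\begin{proposition}\label{step}
Let $\lambda>0$ be a constant. For almost all $i$ the following holds. Suppose we are given
\begin{itemize}
\item an admissible $(L,M)$, an integer $l\geq2$ and a number $0<\beta<1$;
\item an integral $\Q$-Cartier divisor $P$ on $X$ and an integral divisor $M_0\equiv0$ on $T$;
\item an effective $\Q$-Cartier divisor $D$ on $X_\Omega$ not containing $Z$; and
\item a reduced snc divisor $\Sigma^+$ on $T$.
\end{itemize}
Put $Q=\frac1lL-(K_X+B)-P-D$, and assume that
\begin{enumerate}
\item $M-K_T-(d+3+\deg\Sigma^+)A$ is nef;
\item $Q\equiv tN$ with $t\geq\lambda m$, and $\deg Q_T\leq\beta/2$; and
\item $\Theta:=\Lambda+(P_T-M_0)+D_T-\frac1l(L_T-M)\leq(1-\beta)\Sigma^+$.
\end{enumerate}
Then $(L-P,M-M_0)$ is admissible.
\end{proposition}

\begin{proof}
Put $M'=M-M_0$. For large $q$ write $q(l-1)/l=j+s$, with $j$ an integer and $0\leq s<1$. Then
\[q(L-P-K_X)=jL+qQ+sL+q(B+D).\]
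Fix $R\geq0$ on $X$ with $R+K_X+sL\geq0$ for all $s\in[0,1]$, and take $u,u_0$ from Lemma \ref{socle}. For $g\in H^0(X_\Omega,jL)$, the form $gu\vartheta$ is a section of $\omega_{X_\Omega}(q(L-P-K_X))$. The divisor $L-P-K_X$ is integral, so $\Tr(gu\vartheta)/\vartheta$ is a section of $L-P$. By \eqref{restrict} and admissibility,
\begin{equation}\label{contains}
\Tr\big(H^0(T,jM)\,u_0\vartheta_T\big)/\vartheta_T\subseteq H^0(L-P)|_T.
\end{equation}

We have $H^0(T,jM)\,u_0\vartheta_T=H^0(T,\omega_T(q(M'-K_T)-E))$, where $E$ is the integral divisor
\begin{align*}
E&=q(M'-K_T)-jM+\dv u_0+K_T\\
&=q\Theta+(\dv u_0+qQ_T)+(sM+K_T).
\end{align*}
The second term is effective of degree at most $q\beta/2$. The third is bounded above independently of $q$. Put $b=\lceil q(1-\beta)\rceil$. For large $q$ it follows that $E\leq b\Sigma^++E'$, where $E'$ is effective and integral and $b+\deg E'<q$. Consider the trace map
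\[\mathcal G:=F^e_*\omega_T\big(q(M'-K_T)-b\Sigma^+-E'\big)\longrightarrow\omega_T(M'-K_T)=\OO_T(M')\,\vartheta_T.\]
By \eqref{contains}, the image of $H^0(T,\mathcal G)$, divided by $\vartheta_T$, lies in $H^0(L-P)|_T$.

This map of sheaves is surjective. Indeed, at a closed point $z$ choose coordinates in which $\Sigma^+$ is a union of coordinate hyperplanes. As $\operatorname{mult}_zE'\leq\deg E'$, a local equation of $b\Sigma^++E'$ contains a monomial with all exponents less than $q$. So it does not lie in $\mm_z^{[q]}$.

Next we show that $\mathcal G(-A)$ is $0$-regular. We have $\deg(b\Sigma^++E')\leq q(\deg\Sigma^++1)$. By (1) and Lemma \ref{degree}(1), the divisor
\[q\big(M'-K_T-(h+2)A\big)-b\Sigma^+-E'\]
is nef for $1\leq h\leq d$. So $H^h(T,\mathcal G(-(h+1)A))$ is the cohomology of $\omega_T(qA)$ twisted by a nef divisor. It vanishes for $q\gg0$ by Theorem \ref{vanish}.

Thus $\mathcal G(-A)$ is globally generated, and its sections map onto a base point free subspace $U\subseteq H^0(T,M'-A)$. Therefore $H^0(L-P)|_T$ contains the span of $U\cdot H^0(T,A)$. This subspace of $H^0(T,M')$ is base point free and defines a closed embedding.
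\end{proof}

\subsection{Two applications}

Subtracting multiples of $K_X+B$ shows that, in the Calabi--Yau case, the log discrepancies on $T$ stay away from zero.

\begin{proposition}\label{gap}
Suppose that $(X,B)$ is klt, $K_X+B\equiv0$ and $IB$ is integral for a constant $I$. Then $\Lambda\leq(1-\epsilon)\Sigma$ for some constant $\epsilon>0$.
\end{proposition}

\begin{proof}
Number the components of $\Sigma$. Let $\Sigma_1$ be the sum of those whose coefficient in $\Lambda$ tends to $1$. The other coefficients are at most $1-\epsilon$ for a constant $0<\epsilon<1$. Suppose for contradiction that $\Sigma_1\neq0$.

Apply Lemma \ref{dirichlet} to $I(K_T+\Lambda)$ with $\gamma=\epsilon/2$. Put $P=\tau I(K_X+B)$ and $\Xi=P_T-M_0$. Along a component of $\Sigma_1$, the coefficient of $P_T$ is an integer minus $\tau I$ times the log discrepancy. That log discrepancy is positive and tends to zero. So $\Xi$ has negative coefficients along $\Sigma_1$. Since $\Xi\equiv0$, it also has a positive coefficient.

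By \eqref{start} and Bertini's theorem, there is $g\in H^0(X_\Omega,cG)$ such that $A_1=A+\dv(g|_T)$ is effective and $\Sigma^+=\Sigma+A_1$ is reduced and snc. Put $\Phi=cG_T-A\geq0$, so that $(cG+\dv g)_T=\Phi+A_1$. This divisor has degree at most $cc_1$.

Let $c_2=\deg\Sigma+1$, so that $c_2A-\Sigma$ is very ample by Lemma \ref{degree}(1). Choose positive rational constants $\beta$ and $\kappa$ with
\[\beta(1+cc_1c_2)\leq\epsilon/2,\qquad\kappa\leq\beta c_2,\qquad\kappa cc_1\leq\beta/2.\]
For $\nu$ large and divisible, depending on $i$, set
\[L=\nu cc_2G,\quad M=\nu(c_2A-\Sigma),\quad l=\nu/\beta,\quad D=(\beta c_2-\kappa)(cG+\dv g).\]
By \eqref{start} we have $H^0(T,M)\subseteq H^0(T,\nu c_2A)\subseteq H^0(L)|_T$, so $(L,M)$ is admissible. Moreover
\[\tfrac1l(L_T-M)=\beta c_2\Phi+\beta\Sigma,\qquad D_T\leq\beta c_2(\Phi+A_1).\]

We claim that $(L-sP,M-sM_0)$ is admissible for every integer $s\geq0$. Assume this for $s$. We check the hypotheses of Proposition \ref{step} with $\lambda=\kappa c$. Condition (1) holds because $\nu$ is large and $M_0\equiv0$. Condition (2) holds because $Q\equiv\kappa cmN$ and $\deg Q_T=\kappa c\deg G_T\leq\beta/2$. For (3), we have
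\[\Theta=\Lambda+\Xi+D_T-\tfrac1l(L_T-M-s\Xi),\]
and there are three kinds of prime divisor to consider.
\begin{itemize}
\item Outside $\Sigma^+$, both $\Lambda$ and $\Xi$ vanish, and the coefficients of $\Theta$ are at most $0$.
\item Along $\Sigma_1$, the divisor $\Xi$ is negative, and the coefficients are at most $1-\beta$.
\item Along the rest of $\Sigma^+$, we use $L_T-M-s\Xi\geq0$, which holds by admissibility. The coefficients are at most $1-\epsilon+\epsilon/2+\beta cc_1c_2\leq1-\beta$.
\end{itemize}
This proves the claim. Hence $L_T-M-s\Xi\geq0$ for all $s$. This is impossible, as $\Xi$ has a positive coefficient.
\end{proof}

Subtracting multiples of $N$ instead bounds $m$.

\begin{proposition}\label{mbounded}
Suppose that $\Lambda\leq(1-\epsilon)\Sigma$ for a constant $0<\epsilon\leq1$. Then $m$ is bounded.
\end{proposition}

\begin{proof}
Suppose $m\to\infty$, so that $\deg N_T\to0$. Put $\beta=\epsilon/2$, and let $\tau$ and $M_0$ be given by Lemma \ref{dirichlet} for $N_T$ with $\gamma=\beta$. Choose constants
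\[\lambda'=\frac{\beta}{2c_1},\qquad0<\lambda<\frac{\lambda'}{4cc_1},\]
and put $t_0=\lfloor\lambda'm\rfloor$.

For $l$ large and divisible, depending on $i$, put $L=l(K_X+B+t_0N)$ and $\nu=l(t_0-2)/(cm)$. Since $K_X+B+2N$ is big, there is $g\in k(X)^*$ with $L+\dv g\geq\nu cG$. Put $M=\nu A-\dv(g|_T)$. Then $(L,M)$ is admissible by \eqref{start}, and
\begin{equation}\label{lower}
\frac{\deg M}{l}\geq\frac{t_0-2}{cm}\geq\frac{\lambda'}{2c}.
\end{equation}

Write $t_s=t_0-s\tau/l$, so that $L-s\tau N=l(K_X+B+t_sN)$. Suppose that $(L-s\tau N,M-sM_0)$ is admissible and that $t_s\geq\lambda m+\tau$. We apply Proposition \ref{step} with $P=\tau N$, $D=0$ and $\Sigma^+=\Sigma$. Condition (1) holds because $\nu$ is large. Condition (2) holds because $Q=(t_s-\tau)N$ and $t_0\deg N_T\leq\beta/2$. Condition (3) holds because $\Theta\leq\Lambda+\tau N_T-M_0\leq(1-\beta)\Sigma$. So admissibility passes from $s$ to $s+1$.

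We therefore reach an $s$ for which $(L-s\tau N,M-sM_0)$ is admissible and $t_s<\lambda m+\tau$. Since $M_0\equiv0$, comparing degrees gives
\[\frac{\deg M}{l}\leq\deg(K_T+\Lambda)+t_s\deg N_T\leq\frac{(2+\tau+\lambda m)c_1}{m}\leq2\lambda c_1.\]
This contradicts \eqref{lower} and the choice of $\lambda$.
\end{proof}

\section{Birationality and Boundedness}\label{S-res}

We can now bound the Seshadri constant and deduce the theorems of the introduction.

\begin{theorem}\label{seshadri}
There are $p_0$ and $\eta_0>0$, depending only on $n$ and $I$, such that $\eta(N)\geq\eta_0$ under the hypotheses of Theorem \ref{Main}. The same holds under the hypotheses of Theorem \ref{Main3}, with $p_0$ and $\eta_0$ depending only on $n$, $\epsilon$ and $\delta$.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of examples with $p\to\infty$ and $\eta(N)\to0$. In both cases they are polarised pairs, and the non-zero coefficients of $B$ are bounded away from zero. Put $m=\lfloor6n/\eta(N)\rfloor+3$. Then $m\to\infty$, while $m\eta(N)$ is bounded.

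Theorem \ref{fibration} gives subfields adapted to $m$, so the constructions of Section \ref{S-model} apply. We have $\Lambda\leq(1-\epsilon)\Sigma$ for some constant $\epsilon>0$. In the first case this is Proposition \ref{gap}, and in the second it is the $\epsilon$-lc hypothesis. By Proposition \ref{mbounded} the integer $m$ is bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Main3}]
Take $m_0>2+6n/\eta_0$ and apply Lemma \ref{jets}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Take any sequence of examples with $p\to\infty$. It suffices to show that, for almost all $i$, a constant multiple of $N$ is very ample and $X$ is Cohen--Macaulay and liftable. Indeed, if the theorem failed, we could choose the $i$th example with $p>i$ and violating the conclusion for $m_1=i!$.

By Theorem \ref{seshadri} there is a constant $m$ with $(m-2)\eta(N)>6n$. As $(mN)^n\leq m^nv$, the field $\KK=k$ is adapted to $m$. We work with the model $(T,\Sigma)$ of Proposition \ref{model} over $k$. It is birational to $X$, and it is a specialisation of a log smooth couple $(\mathbf T,\mathbf\Sigma)$ over the ultraproduct $\mathbf k$. By Proposition \ref{gap} we have $\Lambda\leq(1-\epsilon)\Sigma$ for a rational constant $0<\epsilon<1$. Since $K_X+B\equiv0$, the negativity lemma shows that $(T,\Lambda)$ and $(X,B)$ have the same log discrepancies.

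First we arrange that every prime divisor $S$ of $X$ appears on $T$. If $S$ is exceptional over $T$, then
\[1\geq a(S,T,\Lambda)\geq(1-\epsilon)\,a(S,T,\Sigma)+\epsilon\,a(S,T,0).\]
Here $a(S,T,\Sigma)$ is a non-negative integer and $a(S,T,0)\geq2$. So $a(S,T,\Sigma)=0$ and $a(S,T,0)\leq1/\epsilon$. Thus $v_S$ is a monomial valuation along a stratum of $\Sigma$, whose weights sum to at most $1/\epsilon$. There are finitely many such valuations over $(\mathbf T,\mathbf\Sigma)$. Replace $\mathbf T$ by a smooth projective toroidal model extracting them all, replace $\mathbf\Sigma$ by its reduced preimage, choose a new very ample divisor, and specialise. The conclusions of Proposition \ref{model} and the inequality $\Lambda\leq(1-\epsilon)\Sigma$ persist.

Let $E\leq\Sigma$ be the sum of the divisors on $T$ which are exceptional over $X$, and let $G'$ be the strict transform of $G$. The effective divisor $G_T$ is supported on $\Sigma$ and has bounded degree. So $\gamma G_T\leq\frac\epsilon2\Sigma$ for a rational constant $\gamma>0$. The divisors $E$ and $G'$ are bounded integral combinations of the components of $\Sigma$, so we may regard them as independent of $i$.

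By the Hodge index theorem, numerical triviality of a combination of $K_T$ and the components of $\Sigma$ is detected by finitely many intersection numbers. These numbers agree on $\mathbf T$ and on almost all $T$. Let $\Lambda^0$ have the coefficients of $\Lambda$ at one index where all the preceding statements hold. Then $K_{\mathbf T}+\Lambda^0\equiv0$ and $\Lambda^0\leq(1-\epsilon)\Sigma$, and $\Lambda^0$ is effective outside $E$.

Let $\Delta$ have coefficient $1-\epsilon/2$ along $E$ and agree with $\Lambda^0+\gamma G'$ elsewhere. Then $(\mathbf T,\Delta)$ is klt. The divisor $D=\Delta-\Lambda^0$ has constant coefficients, and $D\equiv K_{\mathbf T}+\Delta$. On $T$, the divisor $D-\gamma G_T$ is effective and supported on $E$. As every prime divisor of $X$ appears on $T$, we get
\begin{equation}\label{rings}
H^0(T,jD)=H^0(X,j\gamma G)\qquad\text{for all }j\geq0.
\end{equation}

The divisor $D$ is big on $\mathbf T$, because $D\geq\gamma H$, where $H$ is the pullback of the hyperplane at infinity. Write $D\sim_\Q A'+E'$ with $A'$ ample and $E'\geq0$. For small rational $s>0$, the divisor $sA'+D-(K_{\mathbf T}+\Delta)$ is ample and $(\mathbf T,\Delta+sE')$ is klt. Hence $(1+s)D\sim_\Q K_{\mathbf T}+\Delta'$ for some klt pair $(\mathbf T,\Delta')$.

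Let $\mathbf X$ be the log canonical model of this pair, given by Theorem \ref{BCHM}. It is normal and Cohen--Macaulay, as it carries a klt pair in characteristic zero. There are birational morphisms $\mu\colon\mathbf T'\to\mathbf T$ and $\psi\colon\mathbf T'\to\mathbf X$ from a smooth projective variety, and a divisible integer $l$, such that
\[l\mu^*D\sim\psi^*\OO_{\mathbf X}(1)+\mathbf E.\]
Here $\OO_{\mathbf X}(1)$ is very ample, and $\mathbf E$ is effective and $\psi$-exceptional.

All of this specialises to almost all $i$. The specialisation of $\mathbf X$ is therefore $\operatorname{Proj}\bigoplus_jH^0(T,jlD)$. By \eqref{rings} and the ampleness of $G$, this is $X$, and $\OO(1)$ corresponds to $l\gamma G\sim l\gamma mN$. So a constant multiple of $N$ is very ample, and $X$ is Cohen--Macaulay.

The variety $\mathbf X$ has a flat projective model over a finitely generated subring $R\subset\mathbf k$. After localising, $R$ is smooth over $\mathbb{Z}$. The map $R\to k$ which defines $X$ then lifts to $W(k)$, and this gives the lift of $X$.

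Finally, put $C=m_1N$, a very ample divisor with $C^n\leq m_1^nv$. Adjunction on a general curve section gives $B\cdot C^{n-1}=-K_X\cdot C^{n-1}\leq(n+1)C^n$. The non-zero coefficients of $B$ are at least $1/I$, so $\operatorname{Supp}B$ has bounded degree as well. Hence the couples $(X,\operatorname{Supp}B)$ are bounded over $\mathbb{Z}$.
\end{proof}

\begin{remark}
The same proof gives Theorem \ref{Main2} for $\epsilon$-lc Calabi--Yau pairs whose non-zero coefficients are at least $\delta$, with constants depending on $n$, $\epsilon$, $\delta$ and $v$. In that case Proposition \ref{gap} is not needed.
\end{remark}

\end{document}
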